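\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\PP{\mathbf{P}}
\def\OO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cQ{\mathcal{Q}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\mm{\overline{\mathcal{M}}}
\def\ch{\mathrm{ch}}
\def\vol{\mathrm{vol}}

\begin{document}
\title{The Kodaira dimension of Severi varieties with marked nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space of nodal plane curves of degree $d\geq 100$ and geometric genus $g$, with an ordering of the branches at the nodes, is of general type for $4\leq g\leq d(d-24)/15$. The main tool is a Chern class inequality for the logarithmic cotangent sheaf of the universal curve.
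\end{abstract}

\maketitle

The Severi variety $V_{d,g}\subset |\OO_{\PP^2}(d)|$ parametrizes irreducible complex plane curves of degree $d$ whose singularities are $\delta:={d-1\choose 2}-g$ nodes. It is smooth of dimension $3d+g-1$, and it is irreducible by a theorem of Harris \cite{H}. The question whether such curves can be described by free parameters goes back to Severi. When the nodes can be placed in general position, which requires $3\delta\leq d(d+3)/2$, one chooses them first and then solves linear equations for the curve. This is how Severi proved that $\cM_g$ is unirational for $g\leq 10$, see \cite{AC}, \cite{Ve}.

In the other direction, $V_{d,g}$ dominates $\cM_g$ when the Brill--Noether number
$$\rho:=3d-2g-6$$
is non-negative. It is then not unirational as soon as $\cM_g$ is of general type. This holds for $g\geq 24$ by \cite{HM}, \cite{EH}, and we refer to \cite{F} for the recent results in lower genus. For large $d$, however, most pairs $(d,g)$ satisfy both $\rho<0$ and $3\delta>d(d+3)/2$, and neither argument applies.

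In this paper we study the problem when the nodes are part of the data. For $m\leq \delta$, let $V^m_{d,g}$ be the finite \'etale cover of $V_{d,g}$ parametrizing tuples $(\Gamma,q_1,\ldots,q_{2m})$, where $q_1,\ldots,q_{2m}$ are distinct points on the normalization $\nu:C\rightarrow \Gamma$, such that $\nu(q_{2i-1})=\nu(q_{2i})$ for $i=1,\ldots,m$. We consider the birational quotient
$$\cV^m_{d,g}:=V^m_{d,g}/PGL(3)$$
and call $\cV_{d,g}^{\delta}$ the \emph{marked Severi variety}. Statements about these spaces are meant to hold for each irreducible component. They are the counterparts in the plane of the Hurwitz spaces with ordered branch points, whose Kodaira dimension was studied by Farkas and Mullane \cite{FM}.

When there are few nodes, a variant of Severi's method still produces rational curves.

\begin{proposition}\label{uniruled}
If $4\delta\leq \frac{d(d+3)}{2}-9$, then $\cV^{\delta}_{d,g}$ is uniruled.
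\end{proposition}

Our main result concerns the opposite end, and allows the genus to grow quadratically with the degree.

\begin{theorem}\label{main}
The marked Severi variety $\cV^{\delta}_{d,g}$ is of general type whenever
$$d\geq 100\quad \mbox{and}\quad 4\leq g\leq \frac{d(d-24)}{15}.$$
\end{theorem}

In this range, the Bombieri--Lang conjecture therefore predicts that over any number field the curves with rational nodes and rational nodal tangents are not Zariski dense in $V_{d,g}$.

The case $\rho\geq 0$ follows quickly from known results on $\cM_{g,n}$. The substance of Theorem \ref{main} is the case $\rho<0$, where we know of no published result on the Kodaira dimension beyond the reach of Severi's method. There we prove more, since it suffices to mark a number of nodes proportional to the genus.

\begin{theorem}\label{partial}
Assume $d\geq 5$ and $\rho<0$. Then $\cV^m_{d,g}$ is of general type for every $m\leq \delta$ such that
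$$(g-1-d)(2m+3g-3)>(g-1)(16g+8).$$
\end{theorem}

These results fall short of a complete classification. Asymptotically, they place the change in the nature of $\cV^{\delta}_{d,g}$ between $g=d^2/15$ and $g=3d^2/8$. They do not decide whether $V_{d,g}$ itself is unirational, for the ordering of both the nodes and their branches is used in the proof.

\vskip 4pt

The usual way of proving that a moduli space is of general type is to compare its canonical class with the Hodge class $\lambda$ on a compactification with mild singularities. We have no such compactification of the Severi variety. Instead, we make the comparison on an arbitrary birational model, using only the geometry of the universal curve along a general fibre.

Let $X\subset \cM_{g,n}$ be an irreducible subvariety, where $g\geq 2$ and $n>2g+2$, so that the pointed curves have no automorphisms. Over $X_{\mathrm{reg}}$ we have the universal curve $\cC$, with sections $\cD_1,\ldots,\cD_n$. For a point $x=[C,q_1,\ldots,q_n]\in X_{\mathrm{reg}}$, the vector bundle
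$$W_x:=\Omega_{\cC}\bigl(\log(\cD_1+\cdots+\cD_n)\bigr)_{|C}$$
is the extension defined by the Kodaira--Spencer map,
\begin{equation}\label{ks}
0\longrightarrow T_x^{\vee}X\otimes \OO_C\longrightarrow W_x\longrightarrow K_C(q_1+\cdots+q_n)\longrightarrow 0.
\end{equation}
We write $\mu_{\max}(W_x)$ for the largest slope of a non-zero subsheaf of $W_x$.

\begin{theorem}\label{criterion}
Assume that $X\rightarrow \cM_g$ is generically finite onto its image, and that $\mu_{\max}(W_x)\leq \mu$ for all $x$ in a dense open subset of $X_{\mathrm{reg}}$. If
\begin{equation}\label{numerical}
(g-1-\mu)(n+3g-3)>(g-1)(16g+8),
\end{equation}
then $X$ is of general type.
\end{theorem}

Here is the idea; the details occupy Sections 1 and 2. A curve moving in $X$ gives a fibred surface with $n$ sections, on which the bundles $W_x$ extend to a torsion-free sheaf $\cW$. Each section makes a positive contribution to $\ch_2(\cW)$, and about $13g$ sections are enough to outweigh the singular fibres. If the bundles $W_x$ are not too unstable, Bogomolov's inequality bounds $\ch_2(\cW)$ from above. The two estimates are compatible only if $\Omega_X$ is sufficiently positive along the curve. For Severi varieties, the hypothesis on $W_x$ comes from the linear syzygies among the adjoint curves:

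\begin{theorem}\label{slope}
Let $m>g+1$, and let $X\subset \cM_{g,2m}$ be the closure of the image of a component of $V^m_{d,g}$. Then $\mu_{\max}(W_x)\leq d$ for a general point $x\in X$.
\end{theorem}

The use of Chern class inequalities to control sections of fibred surfaces is due to Parshin and Vojta, cf.\ \cite{Vo}. Bogomolov's inequality was applied to divisor classes on $\mm_g$ by Moriwaki \cite{Mo}, and fibred surfaces arising from free rational curves in moduli were studied by Sernesi \cite{Se2}. The point of our argument is to keep all the directions in $X$, so that $\cW$ has rank $\dim X+1$ rather than two.

\section{Logarithmic cotangent sheaves on fibred surfaces}

In this section we fix $X\subset \cM_{g,n}$ as above, and a number $0<\mu<g-1$ such that $\mu_{\max}(W_x)\leq \mu$ on a dense open subset of $X_{\mathrm{reg}}$.

We first recall some facts about a relatively minimal fibration $f:S\rightarrow B$ in curves of genus $g\geq 2$, with general fibre $F$. No semistability is assumed. We set $K_f:=K_S-f^*K_B$, as well as
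$$\chi_f:=\deg f_*\OO_S(K_f),\qquad e_f:=c_2(S)-4(g-1)\bigl(g(B)-1\bigr).$$
The class $K_f$ is nef by Arakelov's theorem, see \cite{Be}. Noether's formula and Xiao's slope inequality \cite{X} read
\begin{equation}\label{xiao}
e_f=12\chi_f-K_f^2,\qquad K_f^2\geq \frac{4(g-1)}{g}\,\chi_f.
\end{equation}
Comparison with a semistable reduction gives $\chi_f\geq \lambda\cdot B\geq 0$, where $\lambda\cdot B$ is the degree of the Hodge class under the moduli map $B\rightarrow \mm_g$. Finally, let $G$ be a divisor class on $S$ with $G\cdot F=e$. The class $G-\frac{e}{2g-2}K_f$ is orthogonal to $F$, so the Hodge index theorem yields
\begin{equation}\label{hodge}
G^2\leq \frac{e}{g-1}\,K_f\cdot G-\frac{e^2}{4(g-1)^2}\,K_f^2.
\end{equation}

Now let $Z$ be any normal projective variety birational to $X$. We identify a dense open subset $Z^{\circ}\subset Z$ with an open subset of $X_{\mathrm{reg}}$ on which the bound $\mu_{\max}(W_x)\leq \mu$ holds. The universal curve can be extended in codimension one.

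\begin{lemma}\label{model}
There is a smooth open subset $U\subset Z$ containing $Z^{\circ}$, with complement of codimension at least two, and a proper flat extension $\phi:\cC\rightarrow U$ of the universal curve over $Z^{\circ}$, such that:
\begin{enumerate}
\item $\cC$ is smooth, the sections $\cD_i$ extend over $U$, and $\Sigma:=U\setminus Z^{\circ}$ is a smooth divisor, possibly empty.
\item Let $B\rightarrow U$ be a morphism from a smooth irreducible projective curve, whose image meets $Z^{\circ}$ and which pulls $\Sigma$ back to a reduced divisor. Then $S:=\cC\times_U B$ is a smooth surface, relatively minimal over $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over the local ring of each divisorial component of $Z\setminus Z^{\circ}$, we take the minimal regular model of the generic curve. The sections extend to it by properness. We spread out these models and glue them to the given family. After discarding a closed subset of codimension at least two, we obtain (1), and we may assume that $\omega_{\cC/U}$ is nef on every fibre.

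Stratify $\phi^{-1}(\Sigma)$ by smooth varieties. By generic smoothness, after removing a nowhere dense closed subset of $\Sigma$, every stratum is smooth over $\Sigma$. The image of $d\phi$ then contains the tangent space of $\Sigma$ at each point of $\phi^{-1}(\Sigma)$. Hence a curve as in (2) is transverse to $\phi$, and $S$ is smooth. It is relatively minimal because $\omega_{S/B}$ is the pull-back of $\omega_{\cC/U}$.
\end{proof}

We call a curve $B\rightarrow U$ as in (2) \emph{transverse}, and we set
$$P(B):=\max\bigl\{\deg A: A\subset \Omega_{Z|B}\bigr\}\geq 0,$$
the zero subsheaf being allowed. This is the maximum of the Harder--Narasimhan polygon of $\Omega_{Z|B}$. It vanishes if $T_{Z|B}$ is nef, and it equals $K_Z\cdot B$ if $\Omega_{Z|B}$ is nef.

Let $f:S\rightarrow B$ be the fibration induced by a transverse curve. We denote its sections by $D_1,\ldots,D_n$ and set $D:=D_1+\cdots+D_n$. The sections are distinct, but they may meet in an arbitrary way. For this reason we use logarithmic forms in the sense of Dolgachev \cite{Do}. Set $\cW^{0}:=\Omega_{\cC|S}$, and let
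$$\cW\subset \cW^{0}(D)$$
be the subsheaf generated by $\cW^{0}$ and the forms $dz_i/z_i$, where $z_i$ is a local equation of $\cD_i$ in $\cC$. The sheaf $\cW$ is torsion-free, and it restricts to $W_x$ on a fibre lying over $x\in Z^{\circ}$.

\begin{lemma}\label{chern}
One has $2\,\ch_2(\cW)=K_f\cdot(K_f+D)-2e_f$.
\end{lemma}

\begin{proof}
There are exact sequences
\begin{equation}\label{seq}
\begin{gathered}
0\longrightarrow f^*\Omega_{Z|B}\longrightarrow \cW^{0}\longrightarrow \Omega_{S/B}\longrightarrow 0,\\
0\longrightarrow \cW^{0}\longrightarrow \cW\longrightarrow \bigoplus_{i=1}^n\OO_{D_i}\longrightarrow 0.
\end{gathered}
\end{equation}
The first one is exact on the left because it is so generically. For the second one, the forms $dz_i/z_i$ define a surjection $\bigoplus \OO_{D_i}\rightarrow \cW/\cW^{0}$. It is injective at the generic points of the curves $D_i$, hence everywhere, since its source has no subsheaf of finite non-zero length.

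Bundles pulled back from $B$ have $\ch_2=0$. Therefore
$$2\,\ch_2(\cW^{0})=2\,\ch_2(\Omega_S)=K_S^2-2c_2(S)=K_f^2-2e_f.$$
It remains to note that $2\,\ch_2(\OO_{D_i})=-D_i^2=K_f\cdot D_i$, by adjunction.
\end{proof}

\begin{lemma}\label{subsheaf}
If $\cG\subset \cW$ is a subsheaf with $c_1(\cG)\cdot F>0$, then
$$K_f\cdot c_1(\cG)\leq K_f\cdot (K_f+D)+(2g-2)P(B).$$
\end{lemma}

\begin{proof}
By (\ref{seq}), the sheaf $\cQ:=\cW/f^*\Omega_{Z|B}$ has rank one and $c_1(\cQ)=K_f+D$. Set $\cK:=\cG\cap f^*\Omega_{Z|B}$. On a general fibre $\cQ$ is a line bundle, and $\cK$ has non-positive degree, being a subsheaf of a trivial bundle. Hence $\cG/\cK\subset \cQ$ has rank one. Thus $K_f+D-c_1(\cG/\cK)$ is effective, and since $K_f$ is nef,
$$K_f\cdot c_1(\cG/\cK)\leq K_f\cdot(K_f+D).$$

Next, let $H\subset S$ be a general member of a very ample linear system. Then $\cK_{|H}$ is a subsheaf of the pull-back of $\Omega_{Z|B}$ under the finite map $H\rightarrow B$. In characteristic zero, Harder--Narasimhan filtrations commute with finite pull-back, so
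$$H\cdot c_1(\cK)\leq (H\cdot F)\,P(B).$$
This inequality is linear in $H$, hence it holds for all nef classes. Applying it to $K_f$ and adding the two estimates, we obtain the result.
\end{proof}

We can now prove the inequality on which the paper rests.

\begin{proposition}\label{key}
For every transverse curve $B\rightarrow Z$, one has
$$\Bigl(1-\frac{\mu}{g-1}\Bigr)K_f\cdot(K_f+D)\leq 2e_f+2\mu\,P(B).$$
\end{proposition}

\begin{proof}
We extend the Harder--Narasimhan filtration of $\cW$ on the generic fibre of $f$ to a filtration by saturated subsheaves
$$0=\cW_0\subset \cW_1\subset \cdots\subset \cW_{\ell}=\cW.$$
The quotients $\cG_i:=\cW_i/\cW_{i-1}$ are torsion-free. Let $r_i$ be their ranks, and set $G_i:=c_1(\cG_i)$ and $\mu_i:=G_i\cdot F/r_i$. By (\ref{ks}), the bundles $W_x$ are nef of positive degree. Therefore
$$\mu\geq \mu_1>\cdots>\mu_{\ell}\geq 0\quad\mbox{and}\quad \mu_1>0.$$
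In particular, Lemma \ref{subsheaf} applies to each of $\cW_1,\ldots,\cW_{\ell}$.

We claim that $2\,\ch_2(\cG_i)\leq G_i^2/r_i$. Otherwise $\cG_i$ has negative discriminant. Bogomolov's theorem \cite[Theorem 7.3.3]{HL} then provides a subsheaf $\cG'\subset \cG_i$ for which the class $\xi:=c_1(\cG')/\mathrm{rk}(\cG')-G_i/r_i$ has positive square and positive degree on ample classes. This forces $\xi\cdot F>0$, contradicting the semistability of $\cG_i$ on the generic fibre.

We now apply (\ref{hodge}) to each $G_i$, drop the non-positive term involving $K_f^2$, and sum by parts. With $\mu_{\ell+1}:=0$, we find
\begin{align*}
2\,\ch_2(\cW)&\leq \sum_{i=1}^{\ell}\frac{G_i^2}{r_i}\leq \frac{1}{g-1}\sum_{i=1}^{\ell}\mu_i\,K_f\cdot G_i\\
&=\frac{1}{g-1}\sum_{i=1}^{\ell}(\mu_i-\mu_{i+1})\,K_f\cdot c_1(\cW_i).
\end{align*}
The coefficients $\mu_i-\mu_{i+1}$ are non-negative and add up to $\mu_1\leq \mu$. The upper bound in Lemma \ref{subsheaf} is non-negative as well, hence
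$$2\,\ch_2(\cW)\leq \frac{\mu}{g-1}\,K_f\cdot(K_f+D)+2\mu\,P(B).$$
We conclude by Lemma \ref{chern}.
\end{proof}

To exploit this, we need a lower bound for the heights $K_f\cdot D_i$. It comes from the Hodge index theorem, as in Mumford's gap principle \cite{Mu}.

\begin{corollary}\label{hodgebound}
For every transverse curve $B\rightarrow Z$, one has $P(B)\geq c\,\chi_f$, where
$$c:=\frac{1}{2\mu g}\Bigl[\Bigl(1-\frac{\mu}{g-1}\Bigr)(n+3g-3)-16g-8\Bigr].$$
\end{corollary}

\begin{proof}
Write $h:=g-1$ and $M:=K_f+D$, so that $M\cdot F=n+2h$. By adjunction, $D\cdot M=\sum_{i\neq j}D_i\cdot D_j\geq 0$. Together with (\ref{hodge}), this gives
$$K_f\cdot M\leq M^2\leq \frac{n+2h}{h}\,K_f\cdot M-\frac{(n+2h)^2}{4h^2}\,K_f^2,$$
and therefore
$$K_f\cdot M\geq \frac{(n+2h)^2}{4h(n+h)}\,K_f^2\geq \frac{n+3h}{4h}\,K_f^2.$$
We substitute this in Proposition \ref{key} and use both parts of (\ref{xiao}):
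\begin{align*}
2\mu\,P(B)&\geq \Bigl[\Bigl(1-\frac{\mu}{h}\Bigr)\frac{n+3h}{4h}+2\Bigr]K_f^2-24\chi_f\\
&\geq \frac{1}{g}\Bigl[\Bigl(1-\frac{\mu}{h}\Bigr)(n+3h)+8h-24g\Bigr]\chi_f.\qedhere
\end{align*}
\end{proof}

\section{Subvarieties of general type in $\cM_{g,n}$}

The constant $c$ in Corollary \ref{hodgebound} does not depend on the model $Z$. We use this freedom twice, first on a smooth model to exclude rational curves, then on a sequence of log canonical models to bound the canonical volume.

\begin{proof}[Proof of Theorem \ref{criterion}]
We may assume that $s:=\dim X>0$. By (\ref{ks}) we have $\mu>0$, and condition (\ref{numerical}) says that $\mu<g-1$ and $c>0$. Hence
\begin{equation}\label{basic}
P(B)\geq c\,(\lambda\cdot B)
\end{equation}
for every transverse curve $B$ on every normal projective model of $X$. We fix a smooth projective model $Y$ with a morphism $Y\rightarrow \mm_g$. The pull-back of the Hodge class, still denoted by $\lambda$, is semiample on $Y$. It is also big, by Torelli's theorem and our hypothesis on $X\rightarrow \cM_g$.

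\vskip 3pt

Suppose first that $Y$ is uniruled. It then carries a family of free rational curves with smooth evaluation map $\PP^1\times T\rightarrow Y$, see \cite[II.3]{Ko}. We apply Lemma \ref{model} with $Z=Y$. The preimage of $Y\setminus U$ has codimension at least two, so a general member $B$ of the family lies in $U$. The preimage of $\Sigma$ is smooth, so by generic smoothness over $T$ the curve $B$ is transverse. Since $B$ is free, $P(B)=0$. Since $B$ moves in a covering family and $\lambda$ is big, $\lambda\cdot B>0$. This contradicts (\ref{basic}).

\vskip 3pt

Thus $Y$ is not uniruled, and $K_Y$ is pseudo-effective by \cite{BDPP}. We fix a rational number $\epsilon>0$ and an effective divisor $\Delta\sim_{\mathbb Q}\epsilon\lambda$ such that $(Y,\Delta)$ is klt. As $K_Y+\Delta$ is big, this pair has a log canonical model $\varphi:Y\dashrightarrow Z$ by \cite{BCHM}. The variety $Z$ is normal and birational to $Y$, the class $A:=K_Z+\varphi_*\Delta$ is ample, and
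$$A^s=\vol(K_Y+\epsilon\lambda).$$

Let $B\subset Z$ be a general complete intersection curve cut out by sufficiently high multiples of $A$, so that $B\equiv kA^{s-1}$ for some $k>0$. By Bertini's theorem, $B$ is transverse. Since $Z$ is normal and not uniruled, Miyaoka's generic semipositivity theorem \cite[Corollary 8.6]{Mi} states that $\Omega_{Z|B}$ is nef. Hence
$$P(B)=K_Z\cdot B\leq A\cdot B=k\,A^s.$$
On a common resolution of $Y$ and $Z$, the pull-backs of $\lambda$ and $A$ are nef, and the general curve $B$ lifts to a complete intersection of the same class $kA^{s-1}$. The Khovanskii--Teissier inequality \cite[Theorem 1.6.1]{La} gives
$$\lambda\cdot B=k\,\lambda\cdot A^{s-1}\geq k\,(\lambda^s)^{\frac{1}{s}}\,(A^s)^{\frac{s-1}{s}}.$$
Combining these estimates with (\ref{basic}), we obtain
$$\vol(K_Y+\epsilon\lambda)\geq c^s\,\lambda^s>0.$$
The right hand side is independent of $\epsilon$. By continuity of the volume, $K_Y$ is big.
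\end{proof}

\section{Vector fields on the universal nodal curve}

We now turn to plane curves. Let $\cC\rightarrow V:=V_{d,g}$ be the normalization of the universal nodal curve. It is smooth over $V$, the map $\cC\rightarrow V\times \PP^2$ is unramified, and the preimage of the nodes is a divisor $\cN\subset \cC$ which is \'etale over $V$. We fix a curve $\Gamma=\{\Phi=0\}$ in $V$, with set of nodes $N$ and normalization $\nu:C\rightarrow \PP^2$, and set
$$L:=\nu^*\OO_{\PP^2}(1),\qquad \cT:=T_{\cC}(-\log \cN)_{|C}.$$
Thus $\cT$ consists of the sections of $T_{\cC|C}$ whose values at the points of $C\cap \cN$ are tangent to $\cN$.

We use two classical facts, see \cite{AC}, \cite{H}. The nodes impose independent conditions on curves of degree $j\geq d-3$, that is, $H^1(\cI_N(j))=0$. Furthermore,
$$T_{\Gamma}V=H^0\bigl(\PP^2,\cI_N(d)\bigr)/\langle \Phi\rangle.$$

\begin{proposition}\label{generated}
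The vector bundle $\cT\otimes L$ is generically generated by its global sections.
\end{proposition}

\begin{proof}
We introduce the syzygy sheaf of the adjoint curves of degree $d$,
$$0\longrightarrow E\longrightarrow H^0\bigl(\cI_N(d)\bigr)\otimes \OO_{\PP^2}\longrightarrow \cI_N(d)\longrightarrow 0.$$
The evaluation map is surjective, because $\cI_N$ is $(d-2)$-regular. We have $H^1(E)=0$ by construction, and $H^2(E(-1))\cong H^1(\cI_N(d-1))=0$. Hence $E$ is $1$-regular and $E(1)$ is globally generated.

We regard $T_{\cC|C}$ as a subbundle of $(T_{\Gamma}V\otimes \OO_C)\oplus \nu^*T_{\PP^2}$ and work in affine coordinates. Over a smooth point $p\in \Gamma$, its fibre consists of the pairs $(G,v)$ with
$$G(p)+d\Phi_p(v)=0.$$
Consider the morphism
$$\alpha:\nu^*E\longrightarrow (T_{\Gamma}V\otimes \OO_C)\oplus \nu^*T_{\PP^2},\qquad G\mapsto (G,0).$$
At a general point of $C$, its image is the set of pairs $(G,0)$ with $G(p)=0$. This is precisely the kernel of the projection $T_{\cC|C}\rightarrow \nu^*T_{\PP^2}$. In particular, $\alpha$ factors through the subbundle $T_{\cC|C}$.

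We claim that $\alpha$ takes values in $\cT$. Let $q\in C$ lie over a node $p$. Differentiating the condition of being a singular point, we see that the tangent space of $\cN$ at $q$ consists of the pairs $(G,v)\in T_{\Gamma}V\oplus T_p\PP^2$ with
$$dG_p+\mathrm{Hess}_p(\Phi)(v,\cdot)=0.$$
A local section of $E$ near $p$ is a relation $\sum_j u_jG_j=0$, where $G_j\in H^0(\cI_N(d))$ and the $u_j$ are local functions. Its image under $\alpha$ has the value $(G,0)$ at $q$, where $G=\sum_j u_j(p)G_j$. Since $G_j(p)=0$, differentiating the relation at $p$ gives $dG_p=0$. Hence $(G,0)$ is tangent to $\cN$, as claimed.

Finally, $PGL(3)$ acts on $\cC$ preserving $\cN$. This gives a morphism $\beta:\mathfrak{pgl}_3\otimes \OO_C\rightarrow \cT$, whose composition with the projection to $\nu^*T_{\PP^2}$ is surjective. Therefore
$$\alpha+\beta:\nu^*E\oplus (\mathfrak{pgl}_3\otimes\OO_C)\longrightarrow \cT$$
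is generically surjective. Its source becomes globally generated after tensoring with $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slope}]
By generic smoothness, a general point $x\in X$ is the image of a point $(\Gamma,q_1,\ldots,q_{2m})$ at which the map from the given component of $V^m_{d,g}$ to $X$ is submersive. The differential of the map between universal curves is then surjective along $C$. The $2m$ marked sections are contained in $\cN$, so this differential induces a generically surjective morphism $\cT\rightarrow W_x^{\vee}$. By Proposition \ref{generated}, the bundle $W_x^{\vee}\otimes L$ is generically generated by global sections. Its quotients have non-negative degree, that is, $\mu_{\max}(W_x)\leq \deg L=d$.
\end{proof}

\section{The Kodaira dimension of $\cV^m_{d,g}$}

We recall the number of moduli of nodal plane curves. If $\rho\geq 0$, then $V_{d,g}$ dominates $\cM_g$, see \cite{AC}. If $\rho<0$ and $d\geq 5$, its image in $\cM_g$ has dimension $3d+g-9$, by Sernesi's theorem \cite{Se1} and the irreducibility of $V_{d,g}$.

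\begin{proof}[Proof of Theorem \ref{partial}]
The hypothesis implies $m>g+1$. Fix a component of $\cV^m_{d,g}$, and let $X\subset \cM_{g,2m}$ be the closure of its image. The component has dimension $3d+g-9$, so by Sernesi's theorem it is generically finite over $X$, and $X$ is generically finite over its image in $\cM_g$. By Theorem \ref{slope}, we may apply Theorem \ref{criterion} with $n=2m$ and $\mu=d$. Thus $X$ is of general type, and so is any generically finite cover of $X$.
\end{proof}

In the Brill--Noether range we argue differently.

\begin{proposition}\label{bn}
Assume $g\geq 4$ and $\rho\geq 0$. If $g\geq 24$ or $d\geq 2g+15$, then $\cV^{\delta}_{d,g}$ is of general type.
\end{proposition}

\begin{proof}
The pointed curve $[C,q_1,\ldots,q_{2\delta}]$ determines $\Gamma$ as an abstract nodal curve. The line bundle $\OO_{\Gamma}(1)$ is one of the finitely many $(d-3)$-rd roots of $\omega_{\Gamma}$, and $h^0(\OO_{\Gamma}(1))=3$. Hence each component of $\cV^{\delta}_{d,g}$ is generically finite over the closure $X$ of its image in $\cM_{g,2\delta}$, and it suffices to show that $X$ is of general type.

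Suppose that $X$ dominates $\cM_{g,k}$ by forgetting all but the first $k$ points, and that $\cM_{g,k}$ is of general type. The components of a general fibre are birational to subvarieties of $C^{2\delta-k}$. Each of them is generically finite over a power of $C$, hence of general type. Viehweg's additivity theorem for a base of general type \cite{Vi}, applied to the Stein factorization, shows that $X$ is of general type. For $g\geq 24$ we can take $k=0$.

For $4\leq g\leq 23$ we take $k=16$, since $\cM_{g,16}$ is of general type by Logan \cite{Log}. It remains to check that the points $q_1,\ldots,q_{16}$ move freely when $\nu$ is deformed with $C$ fixed. As $d\geq 2g+15$, we have $H^1\bigl(L(-q_1-\cdots-q_{16})\bigr)=0$, and the Euler sequence gives
$$H^1\bigl(C,\nu^*T_{\PP^2}(-q_1-\cdots-q_{16})\bigr)=0.$$
Thus the deformations of $\nu$ are unobstructed, and a first order deformation $\sigma\in H^0(\nu^*T_{\PP^2})$ can take arbitrary values at these $16$ points. The velocities $\dot{q},\dot{q}'$ of two points $q,q'$ lying over a node are determined by
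$$d\nu(\dot{q})-d\nu(\dot{q}')=\sigma(q')-\sigma(q),$$
because the two branches have distinct tangents. They can therefore be prescribed arbitrarily at the first eight nodes, and $X$ dominates $\cM_{g,16}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\rho\geq 0$, Proposition \ref{bn} applies, since $d\geq 100>2g+15$ for $g\leq 23$. Assume $\rho<0$ and set $h:=g-1$. Then
$$h_0:=\frac{3d-7}{2}\leq h\leq h_1:=\frac{d(d-24)}{15}.$$
Since $2\delta=d(d-3)-2h$, the inequality of Theorem \ref{partial} for $m=\delta$ becomes
$$\tau(h):=15h+\frac{d^2(d-3)}{h}<d^2-4d-24.$$
The function $\tau$ is convex, so it is enough to check the two endpoints. For $d\geq 100$, we have
$$\tau(h_0)<\frac{45d-105}{2}+\frac{2d^2}{3}<d^2-4d-24$$
and
\[
\tau(h_1)=d^2-24d+15d\cdot\frac{d-3}{d-24}\leq d^2-24d+15d\cdot\frac{97}{76}<d^2-4d-24.\qedhere
\]
\end{proof}

We end with the case of few nodes.

\begin{proof}[Proof of Proposition \ref{uniruled}]
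Fix a general point of a component of $V^{\delta}_{d,g}$, with nodes $p_1,\ldots,p_{\delta}$. Let $\Lambda$ be the space of forms of degree $d$ which are singular at these points, so that
$$r:=\dim \PP(\Lambda)\geq \frac{d(d+3)}{2}-3\delta\geq \delta+9.$$
In fixed local coordinates at $p_i$, the discriminant of the quadratic part of $G\in \Lambda$ is a quadratic form $Q_i(G)$. Ordering the two branches at $p_i$ amounts to choosing a square root of $Q_i(G)$. Our marked curve is thus a point $y$ of
$$R:=\bigl\{[G,t_1,\ldots,t_{\delta}]:\ t_i^2=Q_i(G)\ \mbox{ for } i=1,\ldots,\delta\bigr\}\subset \PP^{r+\delta},$$
and a neighbourhood of $y$ in $R$ maps injectively to $V^{\delta}_{d,g}$.

The lines through $y$ contained in $R$ are cut out by $2\delta$ equations in $\PP^{r+\delta-1}$. They sweep out a cone of dimension at least $r-\delta\geq 9$. Since $\dim PGL(3)=8$, one of these lines has non-constant image in $\cV^{\delta}_{d,g}$. This is a rational curve through the chosen general point.
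\end{proof}

\end{document}
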